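\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}

\def\Hom{\operatorname{Hom}}
\def\Tor{\operatorname{Tor}}
\def\ord{\operatorname{ord}}
\def\aut{\operatorname{aut}}
\def\H{\mathrm{H}}
\def\D{\mathrm{D}}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\G{\mathcal G}
\def\L{\mathcal L}

\begin{document}

\title{Nearly exact complexes of free modules and the growth of cotangent homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A G-projective module over a local ring is given by a complex of free modules which is exact and has exact dual.
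We prove an inequality which restricts the ranks of any minimal complex of free modules that is exact, or has small homology, in a long range of degrees.
The cotangent complex of a local ring of residue characteristic zero cannot satisfy it unless the ring is a complete intersection.
This proves Herzog's conjecture on cotangent homology in characteristic zero, for homology and cohomology with arbitrary nonzero finitely generated coefficients.
The same inequality proves Vigu\'e-Poirrier's conjecture: the Betti numbers of the free loop space of a rationally hyperbolic finite complex grow exponentially.
\end{abstract}

\tableofcontents

\section{Introduction}

G-projective modules go back to the work of Auslander and Bridger \cite{ABr}.
They are the syzygies in complete resolutions, that is, in exact complexes $F$ of finitely generated free modules whose duals are also exact.
Takahashi \cite{Ta} studied the class $\G$ of these modules together with its orthogonal class, which consists of the modules $N$ such that all the complexes $\Hom(F,N)$ are exact.
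His aim was to decide when $\G$ is contravariantly finite.
His conjecture on this was proved by Christensen, Piepmeyer, Striuli and Takahashi \cite{CPST}, and Mifune and Tanigawa \cite{MT} have since classified all contravariantly finite resolving subcategories over a henselian local ring.

We do not return to approximations here.
We take up a question which lies beneath that theory: which minimal complexes of free modules can be exact, or orthogonal to some nonzero module, in all high degrees?
We shall give a necessary condition, which remains valid when the homology is only small.

Throughout, rings are commutative and local rings are noetherian.
Our main example is the cotangent complex of a surjection $Q\to R$ of local rings, whose homology and cohomology with coefficients in $N$ are the Andr\'e--Quillen modules $\D_n(R/Q;N)$ and $\D^n(R/Q;N)$.
In 1980 Herzog \cite{He} proposed the following.

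\begin{conj}\label{herzog}
Let $R$ be a quotient of a regular local ring $Q$.
If $\D_n(R/Q;R)=0$ for all $n\gg0$, then $R$ is a complete intersection.
\end{conj}

Herzog proved this for rings of characteristic zero over which all modules have rational Poincar\'e series.
The statement with coefficients in the residue field is a theorem of Avramov and Halperin \cite{AH} in characteristic zero and of Avramov \cite{Av2} in general; see also \cite{BI}.

There is a parallel problem in topology.
A simply connected finite CW complex $X$ is {\it rationally hyperbolic} if $\pi_*(X)\otimes\Q$ is infinite-dimensional.
Let $\L X$ be its free loop space.
Motivated by Gromov's work \cite{Gr} on closed geodesics, Vigu\'e-Poirrier \cite{VP} made the following conjecture in 1984.

\begin{conj}\label{vigue}
If $X$ is rationally hyperbolic, then there is $\mu>1$ such that $\sum_{j\le n}\dim\H^j(\L X;\Q)\ge\mu^n$ for all $n\gg0$.
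\end{conj}

This is known for wedges of spheres \cite{VP}, for coformal spaces and for connected sums \cite{La1,La2}, and for further classes; see \cite{FHT2}.
To our knowledge, both conjectures have remained open in general.
We shall prove Conjecture \ref{herzog} in residue characteristic zero, and Conjecture \ref{vigue} in full.

First, we attach to each complex $N$ with finite length homology a function $\psi_N(t)$, which measures how nearly exact $N\otimes G$ can be for a perfect complex $G$.
This function obeys the same interpolation inequality as the absolute value of a polynomial (Theorem \ref{interp}).
From this we deduce our main tool, Theorem \ref{remez}.
It shows that a minimal complex $F$ whose ranks behave on average like $\lambda^n/n$ is far from exact: for every such $N$ that is not acyclic, the homology of $N\otimes F$ has exponential growth rate $\lambda$ (Theorem \ref{logthm}).

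Next, we show that the ranks of the cotangent complex behave in this way.
Let $Q$ contain $\Q$, and let $R=Q/I$, where $I$ has finite projective dimension and is not generated by a regular sequence.
Theorem \ref{cot} says that for {\it every} nonzero finitely generated $R$-module $N$, neither $\D_*(R/Q;N)$ nor $\D^*(R/Q;N)$ is bounded.
If $N$ has finite length, then both grow exponentially, at a rate independent of $N$.
In particular, the cotangent complex never agrees in high degrees with a complete resolution.

Finally, let $X$ be rationally hyperbolic, and put $\lambda=\limsup(\operatorname{rank}\pi_n(X))^{1/n}>1$.
Theorem \ref{loop} gives a number $\kappa$ such that each interval $[n,\kappa n]$ with $n\gg0$ contains an integer $j$ with
$$
\dim\H^j(\L X;\Q)\ge\lambda^j/j^\kappa .
$$
The rate $\lambda$ is best possible.
It follows that a generic metric on a closed simply connected rationally hyperbolic manifold has exponentially many closed geodesics.

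The idea of playing the ranks of the cotangent complex against the behavior of Poincar\'e series is Herzog's; Theorem \ref{remez} takes the place of his rationality hypothesis.
Lemma \ref{nil} is a standard tensor nilpotence argument, in the spirit of \cite{Ho}.
We do not prove Conjecture \ref{herzog} in positive residue characteristic.

We close this section by fixing a setting which covers both applications.

\begin{defn}\label{setting}
A {\it local DG algebra} is a graded-commutative DG algebra $A=\bigoplus_{n\ge0}A_n$ of one of the following kinds.
\begin{enumerate}
\item[(a)] $A$ is a local ring, concentrated in degree $0$.
\item[(b)] $A$ is an algebra over the field $A_0$, the differential has degree $-1$ and vanishes on $A_1$, and $\H(A)$ is finite-dimensional.
\item[(c)] $A$ is an algebra over the field $A_0$, the differential has degree $+1$, $A_1=0$, and $\H(A)$ is finite-dimensional.
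\end{enumerate}
Degrees are written as subscripts in all three cases.
We put $\sigma=1$ in cases (a), (b) and $\sigma=-1$ in case (c).
We denote by $\m$ the homogeneous maximal ideal and put $k=A/\m$.
The shift $\Sigma^a$ raises degrees by $a$, so the translation functor of the derived category is $\Sigma^\sigma$.
Triangles are exact triangles of that category, and $\otimes$ means $\otimes_A$.
\end{defn}

\section{Minimal complexes}

This section collects the elementary facts that we need.
Until the end of Section \ref{secnear}, $A$ is a local DG algebra and modules are DG $A$-modules.

\begin{defn}
\begin{enumerate}
\item For a module $X$, let $h_n(X)$ be the length of $\H_n(X)$ over $A_0$, and put $h_X(t)=\sum_nh_n(X)t^n$ for $t>0$.
We call $X$ {\it finite} if $\ell(X):=h_X(1)$ is finite, and {\it nonzero} if $\H(X)\ne0$.
\item A {\it minimal complex} is a module $F$ with $\partial F\subseteq\m F$ whose underlying graded module is free, with $\beta_n(F)<\infty$ basis elements in degree $n$ and none for $n\ll0$.
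We put $P_F(t)=\sum_n\beta_n(F)t^n$.
We call $F$ {\it perfect} if its basis is finite and nonempty.
\end{enumerate}
\end{defn}

For reasons of degree, the differential of a basis element of $F$ involves only basis elements of smaller degree.
Hence $-\otimes F$ preserves quasi-isomorphisms and triangles, and the basis elements of degree less than $a$ span a submodule $F_{<a}$.
We put $F_{\ge a}=F/F_{<a}$ and $F_{[a,b)}=F_{<b}/F_{<a}$.
These are minimal complexes.
So is the tensor product of two minimal complexes, and $P_{F\otimes G}=P_FP_G$.

The module $k$ has a resolution by a minimal complex, which we always denote by $E$.
The series $P_E(t)$ has positive radius of convergence, by Serre's bound in case (a) and by the bar construction in the other cases; see \cite{Av1,FHT1}.

\begin{lem}\label{basic}
\begin{enumerate}
\item For a module $X$ and $n\in\Z$ there is a triangle $\tau_{>n}X\to X\to\tau_{\le n}X$ whose outer terms carry the homology of $X$ in degrees $>n$ and $\le n$ respectively.
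\item Let $N$ be nonzero and finite, and let $n$ be the least integer with $\H_n(N)\ne0$.
There is a triangle $N'\to N\to\Sigma^nk$ whose second map is surjective on homology.
Thus $h_{N'}(t)=h_N(t)-t^n$.
\item If $N$ is finite and $F$ is minimal, then
$h_n(N\otimes F)\le\sum_ih_{n-i}(N)\beta_i(F)$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In cases (a), (b), let $\tau_{>n}X$ consist of $X_{>n+1}$ and the cycles of degree $n+1$.
In case (c), let it consist of $X_{>n}$ and a complement to the cycles in $X_n$.
This is a submodule, and $\tau_{\le n}X$ is the quotient.

(2) Replace $N$ by $\tau_{>n-1}N$.
Then a surjection $\H_n(N)\to k$ is induced by a morphism $N\to\Sigma^nk$.
In case (c) this is because $\m N$ lies in degrees $>n$.

(3) Equality holds for a shift of $k$, since $F$ is minimal.
Use (2) and induction on $\ell(N)$.
\end{proof}

\begin{lem}\label{nil}
Let $N$ be finite, and let $\delta_j:U^j\to V^j$ $(1\le j\le m)$ be morphisms of minimal complexes with $k\otimes\delta_j=0$.
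If $m\ge\ell(N)$, then $N\otimes\delta_1\otimes\cdots\otimes\delta_m$ is zero in the derived category.
\end{lem}

\begin{proof}
We use induction on $\ell(N)$, the case $\ell(N)=0$ being clear.
Take a triangle as in Lemma \ref{basic}(2).
The composite of $N\otimes\delta_1$ with $N\otimes V^1\to\Sigma^nk\otimes V^1$ is zero, so $N\otimes\delta_1$ factors through $N'\otimes V^1$.
Hence the morphism in question factors through $N'\otimes V^1\otimes\delta_2\otimes\cdots\otimes\delta_m$, which is zero by induction.
\end{proof}

\section{Basic properties of $\psi$}

In this section we introduce the function on which everything else depends.

\begin{defn}
For a finite module $N$ and $t>0$, put
$$
\psi_N(t)=\inf_G\frac{h_{N\otimes G}(t)}{P_G(t)},
$$
where $G$ runs through the perfect minimal complexes.
\end{defn}

\begin{prop}\label{psi}
Let $N$ be a finite module.
\begin{enumerate}
\item $\psi_N\le h_N$, and $\psi_{\Sigma^aN}(t)=t^a\psi_N(t)$.
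\item If $N'\to N\to N''$ is a triangle of finite modules, then $\psi_N\le\psi_{N'}+\psi_{N''}$.
\item $\psi_{N\otimes F}=P_F\,\psi_N$ for every minimal complex $F$ with finite basis.
\item If $N$ is nonzero and $P_E(t)<\infty$, then $\psi_N(t)>0$.
\item In cases {\rm(b)} and {\rm(c)}, if $P_E(t)<\infty$, then $\psi_A(t)=1/P_E(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For the inequality, take $G=A$. The equality is clear.

(2) Let $G',G''$ be perfect and put $G=G'\otimes G''$.
By Lemma \ref{basic}(3),
$$
h_{N\otimes G}\le h_{N'\otimes G}+h_{N''\otimes G}\le h_{N'\otimes G'}P_{G''}+h_{N''\otimes G''}P_{G'}.
$$
Divide by $P_G$ and take infima.

(3) For perfect $G$ we have $\psi_NP_FP_G\le h_{N\otimes F\otimes G}\le h_{N\otimes G}P_F$, by the definition and Lemma \ref{basic}(3).

(4) As $E\simeq k$, the K\"unneth formula over $k$ and Lemma \ref{basic}(3) give
$$
h_{N\otimes E}\,P_G=h_{N\otimes G\otimes E}\le h_{N\otimes G}\,P_E .
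$$
Hence $\psi_N(t)\ge h_{N\otimes E}(t)/P_E(t)$.
The map $N\to\Sigma^nk$ of Lemma \ref{basic}(2) and the map $\Sigma^nk\to\Sigma^nk\otimes E$ induced by $A\to E$ have a composite which is nonzero on homology.
This composite factors through $N\otimes E$, so $h_{N\otimes E}(t)>0$.

(5) The proof of (4) gives $\psi_A(t)\ge1/P_E(t)$.
For $G=E_{<n}$ we have $h_G(t)\le1+t^{-\sigma}h_A(t)P_{E_{\ge n}}(t)$.
As $n\to\infty$, the right side tends to $1$ and $P_G(t)$ tends to $P_E(t)$.
\end{proof}

\section{An interpolation inequality}

The goal of this section is to show that $\psi_N$ vanishes to a finite and integral order at every point.

For a minimal complex $F$, put $F_+=F_{\ge0}$ and $F_-=\Sigma^\sigma F_{<0}$.
The basis of $F_+$ lies in degrees $\ge0$, and that of $F_-$ in degrees $\le0$.
There is a triangle $F\to F_+\xrightarrow{\delta}F_-$, where $\delta$ is a component of the differential of $F$.
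In particular $k\otimes\delta=0$.
Given perfect minimal complexes $F^1,\dots,F^m$, we put
\begin{align*}
X^p&=F^1_-\otimes\cdots\otimes F^p_-\otimes F^{p+1}_+\otimes\cdots\otimes F^m_+&&(0\le p\le m),\\
Z^p&=F^1_-\otimes\cdots\otimes F^{p-1}_-\otimes F^{p+1}_+\otimes\cdots\otimes F^m_+&&(1\le p\le m).
\end{align*}

\begin{lem}\label{cut}
Let $N$ be finite, and put $x^p_n=h_n(N\otimes X^p)$ and $y^p_n=h_n(N\otimes F^p\otimes Z^p)$.
For $0\le q\le m$ and $n\in\Z$ the following hold.
\begin{enumerate}
\item $x^q_n\le x^m_n+\sum_{p>q}y^p_n$.
\item $x^q_n\le x^0_n+\sum_{p\le q}y^p_{n-\sigma}$.
\item If $m\ge\ell(N)$, then $x^q_n\le\sum_{p>q}y^p_n+\sum_{p\le q}y^p_{n-\sigma}$.
\end{enumerate}
\end{lem}

\begin{proof}
Applying $\delta$ in the $p$th factor gives triangles $F^p\otimes Z^p\to X^{p-1}\to X^p$.
Consider the induced maps
$$
\H_n(N\otimes X^0)\xrightarrow{\ u\ }\H_n(N\otimes X^q)\xrightarrow{\ v\ }\H_n(N\otimes X^m).
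$$
By the long exact sequences, the kernel of $v$ has length at most $\sum_{p>q}y^p_n$, and the cokernel of $u$ has length at most $\sum_{p\le q}y^p_{n-\sigma}$.
This gives (1) and (2).
If $m\ge\ell(N)$, then $vu=0$ by Lemma \ref{nil}.
The image of $v$ is then a quotient of the cokernel of $u$, which gives (3).
\end{proof}

We obtain the main result of this section by summing these inequalities over all the places at which the complexes can be cut.

\begin{thm}\label{interp}
Let $J\subset(0,\infty)$ be a compact interval, and let $m\ge1$ and $r\ge0$ be integers.
There is a constant $C=C(J,m,r)$ with the following property.
If $N$ is finite and $\H_n(N)=0$ for $|n|>r$, then for all $s\in J$ and all distinct $t_1,\dots,t_m\in J$,
$$
\psi_N(s)\le C\sum_{p=1}^m\psi_N(t_p)\prod_{j\ne p}\frac{|s-t_j|}{|t_p-t_j|}+C\,\ell(N)\prod_{j=1}^m|s-t_j| .
$$
If $m\ge\ell(N)$, then the last term may be omitted.
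\end{thm}

\begin{proof}
In this proof, $C$ denotes various positive constants depending only on $J,m,r$.
We may assume that $t_1<\dots<t_m$ and that $s$ differs from each $t_j$.
Let $q$ be the number of $j$ with $t_j<s$.
Choose perfect minimal complexes $G^1,\dots,G^m$, and put $\theta_j=h_{N\otimes G^j}(t_j)/P_{G^j}(t_j)$.
It is enough to prove the inequality with $\theta_p$ in place of $\psi_N(t_p)$.

For $(a_1,\dots,a_m)\in\Z^m$ we apply Lemma \ref{cut} to $F^j=\Sigma^{-a_j}G^j$.
If $z\ge0$ is a quantity depending on $a_j$, put
$$
\langle z\rangle_j=\frac1{P_{G^j}(t_j)}\sum_{a_j\in\Z}z\,t_j^{a_j}.
$$
Let $\langle z\rangle$ be the result of applying all $m$ of these operations.
All terms are nonnegative, so the order of summation is irrelevant.
Directly from the definitions,
\begin{equation}\label{av}
\langle\beta_n(F^j)\rangle_j=t_j^{-n},\qquad\langle h_n(N\otimes F^j)\rangle_j=\theta_jt_j^{-n}.
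\end{equation}
Summing geometric series, we get
$$
\langle P_{F^j_+}(u)\rangle_j=\frac{t_j}{t_j-u}\quad(0<u<t_j),\qquad
\langle P_{F^j_-}(u)\rangle_j=\frac{u^\sigma t_j}{u-t_j}\quad(u>t_j).
$$
For $u\in J$, both values lie between $C^{-1}|u-t_j|^{-1}$ and $C|u-t_j|^{-1}$.
Because of the ordering of the $t_j$, these formulas apply to every factor of $X^q$ at $u=s$, and to every factor of $Z^p$ at $u=t_p$.

Since $\psi_N(s)P_{X^q}(s)\le h_{N\otimes X^q}(s)$ for each $(a_1,\dots,a_m)$, we obtain
\begin{equation}\label{lower}
\psi_N(s)\le C\prod_j|s-t_j|\cdot\sum_n\langle x^q_n\rangle s^n .
\end{equation}
Put $c_p=\theta_p\prod_{j\ne p}|t_p-t_j|^{-1}$.
By Lemma \ref{basic}(3) we have $y^p_n\le\sum_ih_{n-i}(N\otimes F^p)\beta_i(Z^p)$.
The first factor depends only on $a_p$, and the second only on the other $a_j$.
So \eqref{av} gives
$$
\langle y^p_n\rangle\le\theta_pt_p^{-n}\prod_{j<p}\langle P_{F^j_-}(t_p)\rangle_j\prod_{j>p}\langle P_{F^j_+}(t_p)\rangle_j\le Cc_pt_p^{-n}.
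$$
Consequently,
\begin{equation}\label{tails}
\sum_{n\ge-r}\langle y^p_n\rangle s^n\le\frac{Cc_p}{|s-t_p|}\quad(p>q),\qquad
\sum_{n\le r}\langle y^p_{n-\sigma}\rangle s^n\le\frac{Cc_p}{|s-t_p|}\quad(p\le q).
\end{equation}

The basis of $X^m$ lies in degrees $\le0$, so $x^m_n=0$ for $n>r$.
For $0\le n\le r$, the bound for $x^m_n$ in Lemma \ref{basic}(3) involves only the $\beta_i(X^m)$ with $-r\le i\le0$.
For these $i$ we have $\langle\beta_i(X^m)\rangle\le C$ by \eqref{av}, and hence $\langle x^m_n\rangle\le C\ell(N)$.
In the same way, $x^0_n=0$ for $n<-r$, and $\langle x^0_n\rangle\le C\ell(N)$ for $-r\le n<0$.
Now use Lemma \ref{cut}(1) for $n\ge0$ and Lemma \ref{cut}(2) for $n<0$.
Together with \eqref{tails}, they give
$$
\sum_n\langle x^q_n\rangle s^n\le C\sum_p\frac{c_p}{|s-t_p|}+C\ell(N).
$$
If $m\ge\ell(N)$, use Lemma \ref{cut}(3) instead for $|n|\le r$; the term $C\ell(N)$ then does not occur.
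Substituting in \eqref{lower} completes the proof.
\end{proof}

We write $f\asymp g$ when $f/g$ is bounded above and below by positive constants.

\begin{cor}\label{order}
Let $N$ be nonzero and finite, and let $\rho>0$.
There is an integer $d\ge0$ such that $\psi_N(t)\asymp|t-\rho|^d$ on a punctured neighborhood of $\rho$.
\end{cor}

\begin{proof}
By Proposition \ref{psi}(4), we can choose a compact interval $J\subset(0,\infty)$ which contains $\rho$ in its interior and on which $\psi_N$ is not identically zero.
Suppose that $m\ge1$ satisfies
\begin{equation}\label{small}
\liminf_{t\to\rho}\psi_N(t)/|t-\rho|^{m-1}=0 .
\end{equation}
Given $\epsilon>0$, choose $t_1,\dots,t_m\in J\setminus\{\rho\}$ such that
$$
|t_1-\rho|\le\epsilon,\qquad|t_{p+1}-\rho|\le\tfrac12|t_p-\rho|,\qquad\psi_N(t_p)\le\epsilon|t_p-\rho|^{m-1}.
$$
Then $|t_p-t_j|\ge\frac12|t_p-\rho|$ for $j\ne p$, so $\psi_N(t_p)\prod_{j\ne p}|t_p-t_j|^{-1}\le2^{m-1}\epsilon$.
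Apply Theorem \ref{interp} and let $\epsilon\to0$.
We find that $\psi_N(s)\le C\ell(N)|s-\rho|^m$ on $J$, and that $\psi_N=0$ on $J$ if $m\ge\ell(N)$.

Thus \eqref{small} fails for $m=\ell(N)$.
Let $d+1$ be the least $m$ for which it fails.
The failure is the required lower bound.
The upper bound was just proved if $d\ge1$, and follows from $\psi_N\le h_N$ if $d=0$.
\end{proof}

We denote this integer $d$ by $\ord_\rho N$.

\section{Nearly exact complexes}\label{secnear}

We can now prove the central result of the paper.
It resembles the Remez inequality, which bounds a polynomial on an interval by its size on a fixed fraction of the interval.

\begin{thm}\label{remez}
Let $N$ be a nonzero finite module with $\H_n(N)=0$ for $|n|>r$.
Let $\rho>0$ and $d=\ord_\rho N$.
There are constants $C$ and $w_0$ such that
$$
\sum_{j=a}^{w-1}\beta_j(F)\rho^j\le C\Bigl(\,\sum_{j=a}^{a+2r}\beta_j(F)\rho^j+\sum_{j=w}^{3w}\beta_j(F)\rho^j+w^d\sum_{j=a}^{3w}h_j(N\otimes F)\rho^j\Bigr)
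$$
for every minimal complex $F$ and all integers $0\le a<w$ with $w\ge w_0$.
\end{thm}

\begin{proof}
Let $B$ be the left side, and let $\Theta$ be the expression in parentheses.
We assume $w\ge2r+2$.
The letter $C$ denotes constants depending only on $A,N,r,\rho$.

{\it Step 1: cutting $F$.}
Let $b\in\{a,w,2w\}$.
By Lemma \ref{basic}(3), the module $N\otimes F_{<b}$ has no homology in degrees $\ge b+r$.
So $\H_n(N\otimes F)\to\H_n(N\otimes F_{\ge b})$ is bijective for $n>b+r$.
Let $T_b$ be the cone of the composite
$$
\tau_{>3w}(N\otimes F)\to N\otimes F\to N\otimes F_{\ge b}.
$$
Then $\H_n(T_b)\cong\H_n(N\otimes F_{\ge b})$ for $n\le3w$, and $\H_n(T_b)=0$ for $n>3w$.
Put $M_b=\tau_{\le b+r}T_b$.
By Lemma \ref{basic}(3), the homology of $M_b$ lies in degrees $[b-r,b+r]$, and
\begin{equation}\label{size}
\rho^b\ell(M_b)\le\rho^b\ell(N)\sum_{i=b}^{b+2r}\beta_i(F)\le C\Theta .
\end{equation}
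The remaining part $\tau_{>b+r}T_b$ has the homology of $N\otimes F$ in the degrees $b+r<n\le3w$, and no other homology.

For $b<b'$ in $\{a,w,2w\}$, the octahedral axiom gives a triangle $N\otimes F_{[b,b')}\to T_b\to T_{b'}$.
Let $t\in[\rho/2,2\rho]$, and apply Proposition \ref{psi}(1)--(3) to the rotations of this triangle and of the truncation triangles.
It follows that each of the three numbers
\begin{equation}\label{three}
\psi_{M_b}(t),\qquad\psi_{M_{b'}}(t),\qquad P_{F_{[b,b')}}(t)\,\psi_N(t)
\end{equation}
is at most $C$ times the sum of the other two and $\sum_{j=a}^{3w}h_j(N\otimes F)t^j$.

{\it Step 2: rescaling.}
Let $D\ge1$ be a number to be fixed in Step 3.
The constants $C$ will not depend on $D$; those written $C_D$ may.
For $|x|\le D$, put
$$
t(x)=\rho e^{x/w},\qquad g_b(x)=w^d\rho^b\psi_{\Sigma^{-b}M_b}(t(x))=w^de^{-bx/w}\psi_{M_b}(t(x)).
$$
If $w$ is large in terms of $D$, then $t(x)\in[\rho/2,2\rho]$, and
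$$
|t(x)-t(x')|\asymp|x-x'|/w,\qquad w^d\psi_N(t(x))\asymp|x|^d\quad(x\ne0),
$$
with constants independent of $D$.
The second relation is Corollary \ref{order}.

Take $(b,b')=(a,w)$ in \eqref{three}.
We get
\begin{align}
g_a(x)&\le C\bigl(g_w(x)+|x|^dB+\Theta\bigr)\qquad(0<|x|\le1),\label{e1}\\
B&\le C\bigl(g_a(1)+g_w(1)+\Theta\bigr).\label{e2}
\end{align}
If $d=0$, then $g_b(1)\le C\Theta$ by Proposition \ref{psi}(1) and \eqref{size}, and \eqref{e2} proves the theorem.
Assume from now on that $d\ge1$.
Apply Theorem \ref{interp} to $\Sigma^{-b}M_b$ with $m=d$.
In view of \eqref{size}, for distinct $x_1,\dots,x_d\in[-D,D]$ and $|x|\le D$ we have
\begin{equation}\label{e3}
g_b(x)\le C\sum_{p=1}^dg_b(x_p)\prod_{j\ne p}\frac{|x-x_j|}{|x_p-x_j|}+C\Theta\prod_{j=1}^d|x-x_j| .
\end{equation}

{\it Step 3: bounding $g_w$.}
Put $S_b=\sup_{|x|\le D}g_b(x)$, which is finite by Proposition \ref{psi}(1).
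Taking $(b,b')=(w,2w)$ in \eqref{three}, we get for $0<|x|\le D$
$$
g_w(x)\le Ce^{x}g_{2w}(x)+C_D\Theta,\qquad g_{2w}(x)\le Ce^{-x}g_w(x)+C_D\Theta .
$$
Use \eqref{e3} for $g_w$ with $x_p=-\frac D2(1+\frac pd)$, and for $g_{2w}$ with $x_p=\frac D2(1+\frac pd)$.
The products of quotients in \eqref{e3} are then at most $(4d)^{d-1}$.
Hence
$$
S_w\le Ce^{-D/2}S_{2w}+C_D\Theta,\qquad S_{2w}\le Ce^{-D/2}S_w+C_D\Theta .
$$
Fix $D$ so large that $Ce^{-D/2}\le\frac12$ in both inequalities.
This determines $w_0$, and it gives $S_w\le C\Theta$.

{\it Step 4: bounding $B$.}
Let $0<\epsilon<1$ and $x_p=\epsilon p/d$.
By \eqref{e1} and Step 3, we have $g_a(x_p)\le C(\epsilon^dB+\Theta)$.
Now \eqref{e3} with $x=1$ gives $g_a(1)\le C\epsilon B+C\epsilon^{1-d}\Theta$.
By \eqref{e2} and Step 3,
$$
B\le C\epsilon B+C\epsilon^{1-d}\Theta .
$$
Choosing $\epsilon$ with $C\epsilon\le\frac12$, we obtain the theorem.
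\end{proof}

Suppose that $A$ is a local ring, that $N$ is the Koszul complex on generators of $\m$, and that $F$ is the minimal resolution of a G-projective module or of any other finitely generated module.
Then the third sum in Theorem \ref{remez} vanishes for $a\gg0$.
The following kind of growth is incompatible with this.

\begin{defn}
Let $\lambda>0$.
A minimal complex $F$ is {\it logarithmic of rate $\lambda$} if there is $\gamma>0$ such that
$$
\sum_{j\le n}\beta_j(F)\lambda^{-j}=\gamma\log n+O(1)\qquad(n\to\infty).
$$
\end{defn}

\begin{thm}\label{logthm}
Let $F$ be logarithmic of rate $\lambda$, let $N$ be nonzero and finite, and put $d=\ord_{1/\lambda}N$.
Then $h_j(N\otimes F)=O(\lambda^j)$.
Moreover, there are $\kappa,\epsilon>0$ such that for every $n\gg0$ there is $j\in[n,\kappa n]$ with
$$
h_j(N\otimes F)\ge\epsilon\,\lambda^j/j^{d+1}.
$$
\end{thm}

\begin{proof}
The numbers $\beta_j(F)\lambda^{-j}$ are bounded, so the first assertion follows from Lemma \ref{basic}(3).
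Apply Theorem \ref{remez} with $\rho=1/\lambda$, $a=n$ and $w=un$, where $u\ge2$ is an integer.
The left side is $\gamma\log u+O(1)$, and the first two sums on the right are $O(1)$, uniformly in $u$ and in $n\gg0$.
Hence for a suitable fixed $u$ we have
$$
C(un)^d\sum_{j=n}^{3un}h_j(N\otimes F)\lambda^{-j}\ge1\qquad(n\gg0).
$$
The sum has at most $3un$ terms, and the second assertion follows with $\kappa=3u$.
\end{proof}

\section{Modules of differentials}

This section provides the logarithmic complexes.
Here $k$ has characteristic zero, and $A=k[Y]$ is a local DG algebra of kind (b) or (c).
We assume that it is the free graded-commutative algebra on a graded set $Y$, that each $Y_n$ is finite, and that $\partial Y\subseteq(Y)^2$.
Put
$$
\varepsilon_n=|Y_n|,\qquad\lambda=\limsup\varepsilon_n^{1/n}.
$$
The resolution $E$ is the acyclic closure $A\otimes_kk[\overline Y]$, where $\overline Y$ has one element of degree $n+\sigma$ for each element of $Y_n$; see \cite[\S7.2]{Av1} and \cite[\S16]{FHT1}.
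Thus
\begin{equation*}
P_E(t)=\prod_{n+\sigma\ \mathrm{odd}}(1+t^{n+\sigma})^{\varepsilon_n}\prod_{n+\sigma\ \mathrm{even}}(1-t^{n+\sigma})^{-\varepsilon_n}.\tag{$*$}
\end{equation*}
In particular $\lambda<\infty$.

\begin{prop}\label{dev}
If $\lambda>1$, then there is $\gamma>0$ with $\sum_{j\le n}\varepsilon_j\lambda^{-j}=\gamma\log n+O(1)$.
\end{prop}

\begin{proof}
Put $\rho=1/\lambda$.
Since $\rho^2<\rho$, the series $\sum\varepsilon_n\rho^{2n}$ converges.
So $(*)$ shows that $P_E$ has radius of convergence $\rho$, and that
\begin{equation}\label{logP}
\log P_E(t)=t^\sigma\sum_n\varepsilon_nt^n+O(1)\qquad(0<t<\rho).
\end{equation}
By Proposition \ref{psi}(5) and Corollary \ref{order}, we have $P_E(t)\asymp(\rho-t)^{-d}$ as $t\uparrow\rho$, where $d=\ord_\rho A$.

We claim that $d\ge1$; this divergence at the radius of convergence goes back to Anick \cite{An}.
If $d=0$, then the tails $s_a=\sum_{j\ge a}\beta_j(E)\rho^j$ are finite.
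Apply Theorem \ref{remez} to $N=A$ and $F=E$ with $a\ge1$, and let $w\to\infty$.
We get $s_a\le C(s_a-s_{a+2r+1})$.
Hence $s_a$ decreases geometrically, which is impossible because $\rho$ is the radius of convergence.

Put $c_j=\varepsilon_j\rho^j$, $f(x)=\sum_jc_je^{-jx}$ and $\gamma=d\rho^{-\sigma}>0$.
By \eqref{logP},
$$
f(x)=\gamma\log(1/x)+O(1)\qquad(0<x\le2).
$$
Thus $f(1/n)-f(2/n)$ is bounded.
As $e^{-j/n}-e^{-2j/n}\ge e^{-2}-e^{-4}$ for $n\le j\le2n$, the sums $\sum_{j=n}^{2n}c_j$ are bounded too.
Splitting into dyadic blocks, we conclude that
$$
\Bigl|f(1/n)-\sum_{j\le n}c_j\Bigr|\le\sum_{j\le n}\frac jn\,c_j+\sum_{j>n}c_je^{-j/n}=O(1).\qedhere
$$
\end{proof}

The module of K\"ahler differentials $\Omega_{A/k}$ is free on the elements $\mathrm dy$ with $y\in Y$, and it is minimal because $\partial Y\subseteq(Y)^2$.
Therefore we have the following.

\begin{cor}\label{omega}
If $\lambda>1$, then $\Omega_{A/k}$ is logarithmic of rate $\lambda$.
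\end{cor}

\section{Cotangent homology over local rings}

In this section $(Q,\n,k)$ is a local ring containing $\Q$, and $R=Q/I$ for a proper ideal $I$ of finite projective dimension.

We recall the facts to be used.
The map $Q\to R$ has a {\it minimal model}.
This is a quasi-isomorphism $Q[Y]\to R$, where $Y=Y_{\ge1}$, each $Y_n$ is finite, and $\partial Y\subseteq\n Q[Y]+(Y)^2$; see \cite[\S7.2]{Av1}.
In characteristic zero,
$$
L=R\otimes_{Q[Y]}\Omega_{Q[Y]/Q}
$$
is a cotangent complex of $R$ over $Q$; see \cite{Qu,AH}.
It is a minimal complex of free $R$-modules with $\beta_n(L)=|Y_n|=\dim_k\D_n(R/Q;k)$, and
$$
\D_n(R/Q;N)=\H_n(N\otimes_RL),\qquad\D^n(R/Q;N)=\H^n(\Hom_R(L,N)).
$$
Put $\lambda=\limsup\beta_n(L)^{1/n}$.
If $I$ is generated by a regular sequence, then $L$ is concentrated in degree $1$.
If it is not, then $\lambda>1$ by \cite{AH}; see also \cite[\S4]{Av2}.

\begin{thm}\label{cot}
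Suppose that $I$ is not generated by a regular sequence, and let $N$ be a nonzero finitely generated $R$-module.
There is a number $\kappa$ such that the following hold for every $n\gg0$.
\begin{enumerate}
\item There are $i,j\in[n,\kappa n]$ with $\D_i(R/Q;N)\ne0$ and $\D^j(R/Q;N)\ne0$.
\item If $N$ has finite length, then $i,j$ can be chosen so that these modules have lengths at least $\lambda^i/i^\kappa$ and $\lambda^j/j^\kappa$ respectively.
\end{enumerate}
If $N$ has finite length, then the lengths of $\D_n(R/Q;N)$ and $\D^n(R/Q;N)$ are also $O(\lambda^n)$.
\end{thm}

\begin{proof}
The algebra $k[Y]=k\otimes_QQ[Y]$ has homology $\Tor^Q(k,R)$, which is finite-dimensional.
So it is of kind (b), and Proposition \ref{dev} applies to it.
Hence $L$ is logarithmic of rate $\lambda$.
We now use Theorem \ref{logthm} for the local ring $R$, which is of kind (a).

Let $(-)^\vee$ denote Matlis duality over $R$.
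For a bounded complex $M$ with finite length homology, $M^\vee$ is again finite, and
\begin{equation}\label{matlis}
M^\vee\otimes_RL\cong\Hom_R(L,M)^\vee .
\end{equation}
If $N$ has finite length, then Theorem \ref{logthm} applied to $N$ and to $N^\vee$ gives (2) and the last assertion.

For general $N$, let $K$ be the Koszul complex on $e$ generators of the maximal ideal of $R$.
Then $M=K\otimes_RN$ is nonzero and finite.
If $\H_i(M\otimes_RL)\ne0$, then $\D_{i'}(R/Q;N)\ne0$ for some $i'\in[i-e,i]$.
If $\H^j(\Hom_R(L,M))\ne0$, then $\D^{j'}(R/Q;N)\ne0$ for some $j'\in[j,j+e]$.
So (1) follows from Theorem \ref{logthm} for $M$ and $M^\vee$ and from \eqref{matlis}, after enlarging $\kappa$.
\end{proof}

When $Q$ is regular, the implication (3) $\Rightarrow$ (1) below is Conjecture \ref{herzog} in residue characteristic zero.

\begin{cor}
The following are equivalent.
\begin{enumerate}
\item $I$ is generated by a regular sequence.
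\item For some $n$, the complex $\Sigma^{-n}L_{\ge n}$ is a free resolution of a G-projective $R$-module.
\item $\D_j(R/Q;R)=0$ for all $j\gg0$.
\item $\D^j(R/Q;R)=0$ for all $j\gg0$.
\item For some nonzero finitely generated $R$-module $N$, either $\D_j(R/Q;N)=0$ for all $j\gg0$, or $\D^j(R/Q;N)=0$ for all $j\gg0$.
\end{enumerate}
\end{cor}

\begin{proof}
If (1) holds, then (2) holds with $n=1$.
By the definition of a G-projective module, (2) implies both (3) and (4).
Each of these implies (5), and (5) implies (1) by Theorem \ref{cot}.
\end{proof}

\section{Free loop spaces}

In this last section, $X$ is a rationally hyperbolic simply connected finite CW complex, and $A=\Q[Y]$ is its minimal Sullivan model.
This is a local DG algebra of kind (c) with $|Y_n|=\operatorname{rank}\pi_n(X)$.
The number $\lambda=\limsup|Y_n|^{1/n}$ is greater than $1$ by \cite[\S33]{FHT1}.
Let $\aut X$ be the identity component of the space of self-maps of $X$.

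\begin{thm}\label{loop}
Let $b_j$ be either $\dim\H^j(\L X;\Q)$ or $\operatorname{rank}\pi_j(\aut X)$.
There is a number $\kappa$ such that for every $n\gg0$ there is $j\in[n,\kappa n]$ with $b_j\ge\lambda^j/j^\kappa$.
Moreover, $\limsup b_j^{1/j}=\lambda$.
In particular, Conjecture \ref{vigue} holds.
\end{thm}

\begin{proof}
By Corollary \ref{omega}, the complex $\Omega=\Omega_{A/\Q}$ is logarithmic of rate $\lambda$.

By \cite{VS}, the cohomology of $\L X$ is that of $A\otimes_\Q\Q[\overline Y]$ with the differential which extends $\partial$ and sends $\overline y$ to $-S(\partial y)$.
Here $S$ is the derivation of degree $-1$ with $Sy=\overline y$ and $S\overline y=0$.
This differential preserves word length in $\overline Y$, and the summand of word length one is isomorphic to $\Sigma^{-1}\Omega$.
Hence $\dim\H^j(\L X;\Q)\ge h_{j+1}(\Omega)$.
The lower bound now follows from Theorem \ref{logthm} with $N=A$.
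The whole model is a minimal complex over $A$ with the same ranks as $E$.
Since $P_E$ has radius of convergence $1/\lambda$, Lemma \ref{basic}(3) gives the upper bound on the limit superior.

By \cite[\S11]{Su}, for $j\ge2$ the space $\pi_j(\aut X)\otimes\Q$ is the homology of the complex $\Hom_A(\Omega,A)$ of derivations of $A$, taken at the derivations lowering degree by $j$.
Let $N$ be the graded $\Q$-dual of $A$, which is a nonzero finite module.
Then $\Hom_A(\Omega,A)$ is the graded dual of $N\otimes\Omega$.
So $\operatorname{rank}\pi_j(\aut X)=h_j(N\otimes\Omega)$, and Theorem \ref{logthm} applies again.

Finally, for $m\gg0$ take $n=\lfloor m/\kappa\rfloor$.
The resulting $j$ is at most $m$, so $\sum_{i\le m}b_i\ge\lambda^n/m^\kappa$.
This exceeds $\mu^m$ for $m\gg0$ whenever $1<\mu<\lambda^{1/\kappa}$.
\end{proof}

A Riemannian metric is {\it bumpy} if all its closed geodesics are nondegenerate; such metrics are generic.

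\begin{cor}
Let $M$ be a closed simply connected rationally hyperbolic manifold with a bumpy metric.
Let $\nu(T)$ be the number of geometrically distinct closed geodesics of length at most $T$.
There is $\mu>1$ such that $\nu(T)\ge\mu^T$ for all $T\gg0$.
\end{cor}

\begin{proof}
By Gromov \cite{Gr} and Ballmann and Ziller \cite{BZ}, there are $\alpha,\beta>0$ such that $\nu(T)\ge\alpha\max_{j\le\beta T}\dim\H^j(\L M;\Q)$ for $T\gg0$.
Apply Theorem \ref{loop}.
\end{proof}

The next example shows that the exponent $d+1$ in Theorem \ref{logthm} is optimal, and that the lower bound there need not hold for every $j$.

\begin{ex}
Let $X=S^3\vee S^3$.
Then $P_E(t)=1/(1-2t^2)$, so $\lambda=\sqrt2$ and $\ord_{1/\lambda}A=1$.
The set $Y$ lies in odd degrees, and $w_n=|Y_{2n+1}|=2^n/n+O(2^{n/2})$ is the dimension of the $n$th component of the free Lie algebra on two generators.
Since $X$ is formal, $\Omega$ is quasi-isomorphic to $\H(A)\otimes\Omega$.
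The differential of this complex is dual to the operation of bracketing with the two generators, which is surjective in lengths at least two.
Hence for $n\ge1$ we have $h_{2n+3}(\Omega)=0$ and
$$
h_{2n+4}(\Omega)=2w_n-w_{n+1}\sim2^{n+1}/n^2 .
$$
\end{ex}

Our method gives no useful control of $\kappa$.
In the terminology of \cite{FHT2}, the question below asks whether the exponential growth is controlled.

\begin{ques}
Does the sequence $\bigl(\sum_{j\le n}\dim\H^j(\L X;\Q)\bigr)^{1/n}$ converge to $\lambda$?
\end{ques}

\begin{thebibliography}{99}
\bibitem{An} D. J. Anick, The smallest singularity of a Hilbert series, {\it Math. Scand.} {\bf 51} (1982), 35--44.
\bibitem{ABr} M. Auslander, M. Bridger, {\it Stable module theory}, Mem. Amer. Math. Soc. {\bf 94} (1969).
\bibitem{Av1} L. L. Avramov, Infinite free resolutions, in {\it Six lectures on commutative algebra}, Progr. Math. {\bf 166}, Birkh\"auser, 1998, 1--118.
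\bibitem{Av2} L. L. Avramov, Locally complete intersection homomorphisms and a conjecture of Quillen on the vanishing of cotangent homology, {\it Ann. of Math.} {\bf 150} (1999), 455--487.
\bibitem{AH} L. L. Avramov, S. Halperin, On the non-vanishing of cotangent homology, {\it Comment. Math. Helv.} {\bf 62} (1987), 169--184.
\bibitem{BZ} W. Ballmann, W. Ziller, On the number of closed geodesics on a compact Riemannian manifold, {\it Duke Math. J.} {\bf 49} (1982), 629--632.
\bibitem{BI} B. Briggs, S. B. Iyengar, Rigidity properties of the cotangent complex, {\it J. Amer. Math. Soc.} {\bf 36} (2023), 291--310.
\bibitem{CPST} L. W. Christensen, G. Piepmeyer, J. Striuli, R. Takahashi, Finite Gorenstein representation type implies simple singularity, {\it Adv. Math.} {\bf 218} (2008), 1012--1026.
\bibitem{FHT1} Y. F\'elix, S. Halperin, J.-C. Thomas, {\it Rational homotopy theory}, Grad. Texts in Math. {\bf 205}, Springer, 2001.
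\bibitem{FHT2} Y. F\'elix, S. Halperin, J.-C. Thomas, On the growth of the homology of a free loop space, {\it Pure Appl. Math. Q.} {\bf 9} (2013), 167--187.
\bibitem{Gr} M. Gromov, Homotopical effects of dilatation, {\it J. Differential Geom.} {\bf 13} (1978), 303--310.
\bibitem{He} J. Herzog, Homological properties of the module of differentials, in {\it Atas da 6$^{\,a}$ Escola de \'Algebra (Recife, 1980)}, Soc. Brasil. Mat., 1981.
\bibitem{Ho} M. J. Hopkins, Global methods in homotopy theory, in {\it Homotopy theory (Durham, 1985)}, London Math. Soc. Lecture Note Ser. {\bf 117}, 1987, 73--96.
\bibitem{La1} P. Lambrechts, On the Betti numbers of the free loop space of a coformal space, {\it J. Pure Appl. Algebra} {\bf 161} (2001), 177--192.
\bibitem{La2} P. Lambrechts, The Betti numbers of the free loop space of a connected sum, {\it J. London Math. Soc.} {\bf 64} (2001), 205--228.
\bibitem{MT} Y. Mifune, G. Tanigawa, Contravariantly finite resolving subcategories over commutative local rings are trivial ones, arXiv:2608.25626.
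\bibitem{Qu} D. Quillen, On the (co-)homology of commutative rings, Proc. Sympos. Pure Math. {\bf 17}, Amer. Math. Soc., 1970, 65--87.
\bibitem{Su} D. Sullivan, Infinitesimal computations in topology, {\it Publ. Math. IH\'ES} {\bf 47} (1977), 269--331.
\bibitem{Ta} R. Takahashi, Remarks on modules approximated by G-projective modules, {\it J. Algebra} {\bf 301} (2006), 748--780.
\bibitem{VP} M. Vigu\'e-Poirrier, Homotopie rationnelle et croissance du nombre de g\'eod\'esiques ferm\'ees, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 17} (1984), 413--431.
\bibitem{VS} M. Vigu\'e-Poirrier, D. Sullivan, The homology theory of the closed geodesic problem, {\it J. Differential Geom.} {\bf 11} (1976), 633--644.
\end{thebibliography}

\end{document}
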